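\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cp}{\mathbf C_p}
\newcommand{\PP}{\mathbf P^1}
\newcommand{\JI}{J_{\mathrm I}}
\newcommand{\DD}{\mathbb D}
\newcommand{\Dbar}{\overline{\mathbb D}}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\Rep}{\operatorname{Rep}_{\mathrm I}}

\title[A short proof of repelling density]
{A short proof of the density of repelling periodic points
for $p$-adic rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Truong recently showed that classical repelling periodic points
are dense in the classical Julia set of a cubic rational map over
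$\mathbf C_p$. We give a short proof that uses no normal form and
treats all primes alike. It applies in every degree at least two,
and so proves Hsia's repelling-density conjecture over
$\mathbf C_p$. Suppose that a map has no classical repelling cycle,
and let $M_n$ be the supremum of the spherical derivatives of its
iterates up to time $n$. The maximum principle, applied to one
auxiliary rational function, gives $M_n\leq CM_n^{8/9}$ with $C$
independent of $n$. The iterates are therefore uniformly Lipschitz,
and the classical Julia set is empty. Maps that do have a classical
repelling cycle are covered by a theorem of B\'ezivin.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Fix a prime $p$, write $\Cp$ for the completed algebraic closure of
$\mathbf Q_p$, and consider a map $f\in\Cp(z)$ with $\deg f\geq2$.
A point of $\PP(\Cp)$ belongs to the \emph{classical Julia set}
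$\JI(f)$ if the family $\{f^n\}$ fails to be equicontinuous, in the
chordal metric, on every neighborhood of that point. A cycle in
$\PP(\Cp)$ with multiplier $\lambda$ is \emph{repelling} if
$|\lambda|>1$, and $\Rep(f)$ denotes the union of these cycles.
All periodic points in this paper are classical, that is, they lie
in $\PP(\Cp)$.

Hsia's repelling-density conjecture \cite{hsia}, recorded in
\cite[Conjecture~17.1]{survey}, predicts that $\Rep(f)$ is dense
in $\JI(f)$. Truong \cite{truong} established it for cubic maps.
We give a much shorter proof of his theorem, in which the degree
of $f$ turns out to play no role.

\subsection{The main theorem and background}

\begin{theorem}
\label{thm:main}
For every prime $p$ and every $f\in\Cp(z)$ of degree at least two,
\[
 \JI(f)=\overline{\Rep(f)},
\]
the closure being taken in the chordal topology of $\PP(\Cp)$.
Hence $\JI(f)$ is nonempty exactly when $\Rep(f)$ is nonempty.
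\end{theorem}

The case $\deg f=3$ is \cite[Theorem~1.1]{truong}.

Hsia \cite{hsia} showed that every point of $\JI(f)$ is a limit of
periodic points, without control of their multipliers. B\'ezivin
then reduced the conjecture to a question of existence. His theorem
is the only result from dynamics that we quote, and Truong's proof
relies on it in the same way.

\begin{theorem}[{B\'ezivin \cite[Th\'eor\`eme~3]{bezivin}}]
\label{thm:bezivin}
If $f\in\Cp(z)$ has degree at least two and
$\Rep(f)\ne\varnothing$, then $\JI(f)=\overline{\Rep(f)}$.
\end{theorem}

What remains is to show that $\JI(f)$ is empty whenever $\Rep(f)$
is. This was done for cubic polynomials by Briend--Hsia
\cite{briend-hsia}, for quadratic maps by Doyle--Jacobs--Rumely
\cite{djr}, and for $p>\deg f$ by Favre--Rivera-Letelier
\cite{frl}. For cubic maps, Truong quotes the tame case
\cite{favre,frl} when $p\geq5$. When $p=2$ or $3$, he derives a
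normal form from Rivera-Letelier's fixed-point theorem and examines
its coefficients case by case. More recently, Fan--Nie--Wang
\cite{fnw} used puzzles and return maps to treat maps of any degree
whose classical Julia set contains a nonempty compact
forward-invariant set. They deduced the conjecture for maps with
coefficients in $\overline{\mathbf Q}_p$. We need none of these
results.

\subsection{Outline of the proof}

Assume that $\Rep(f)=\varnothing$. As in \cite{truong}, the aim is
to bound the spherical derivatives $(f^j)^\#$ uniformly; Truong
relates this strategy to an idea of Thomas Silverman for
polynomials. Put
\[
 M_n=\max_{0\leq j\leq n}\ \sup_{x\in\PP(\Cp)}(f^j)^\#(x).
\]
We play two estimates against each other.

The first says that $g=f^j$, for $j\leq n$, has a Lipschitz
constant $L=O(M_n^2)$. This is Lemma~\ref{lem:lipschitz}. It is a
finite-time version of \cite[Lemma~3.7]{truong}, and we prove it
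by the same recursion.

The second is the new step. Fix an iterate $h=P/Q$ of $f$ of
degree $d\geq9$; for a cubic map, $h=f^2$ will do. Consider
\[
 \Phi(x)=\frac{g'(x)^d}{\bigl(P(g(x))-xQ(g(x))\bigr)^2}.
\]
On the unit disk, $|\Phi(x)|$ is comparable to $g^\#(x)^d$ divided
by the square of the chordal distance from $x$ to $h(g(x))$. We
work on a small disk that avoids the critical values of $h$. Where
this distance is at most a small multiple of $L^{-2}$, the
derivative $g^\#$ is bounded, since otherwise $h\circ g$ would have
a repelling fixed point. The maximum principle then gives
$|\Phi|=O(L^4)$ on the rest of the disk. Thus
$g^\#=O(L^{4/d})=O(M_n^{8/9})$.

The finitely many critical values of $h$ cost only a constant
factor. We obtain $M_n=O(M_n^{8/9})$, so $M_n$ is bounded.

The second estimate is modeled on complex function theory.
Quotients of the form $(g')^m/\prod_i(g-a_i)$ are a classical tool
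for studying totally ramified values; compare \cite{bergweiler}.
Here the values $a_i$ are the $h$-preimages of the variable $x$.
Bounding a spherical derivative by its values over finitely many
targets is the theme of Lappan's five-point theorem \cite{lappan}.
The use of such covering results to find repelling cycles goes back
to Baker \cite{baker}, and it motivated Benedetto's non-Archimedean
islands theorem \cite{islands}.

Section~\ref{sec:tools} collects the analytic lemmas, including
the first estimate. Section~\ref{sec:estimate} proves the second
estimate. Section~\ref{sec:uniform} combines the two and deduces
Theorem~\ref{thm:main}.

\subsection*{Notation and conventions}

Let $\OO$ be the ring of integers of $\Cp$. The open and closed
disks in $\Cp$ with center $a$ and radius $r$ are $\DD(a,r)$ and
$\Dbar(a,r)$. With $\|x\|=\max\{1,|x|\}$, the chordal metric and
the spherical derivative of a rational map $g$ are
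\[
 \Delta(x,y)=\frac{|x-y|}{\|x\|\,\|y\|},\qquad
 g^\#(x)=|g'(x)|\frac{\|x\|^2}{\|g(x)\|^2},
\]
extended by continuity to infinity and to the poles. The metric
$\Delta$ is an ultrametric bounded by one, and $\Delta(x,V)$ is the
distance from $x$ to a set $V$. By an \emph{isometry} we mean an
element of $\operatorname{PGL}_2(\OO)$. These maps preserve
$\Delta$, act transitively on $\PP(\Cp)$, and have spherical
derivative one.

We have $(h\circ g)^\#=(h^\#\circ g)\,g^\#$, and at a fixed point
$g^\#$ is the absolute value of the multiplier. Lipschitz constants
refer to $\Delta$ and are always taken to be at least one. An
$L$-Lipschitz map satisfies $g^\#\leq L$.

Let $h=P/Q$ have degree $d\geq1$, where $P,Q\in\OO[y]$ are coprime
and some coefficient is a unit. Let $\rho(h)\in(0,1]$ be the
absolute value of the resultant of the associated forms of degree
$d$. It is unchanged when $h$ is conjugated by an isometry. We use
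the standard facts \cite[Section~2.4]{silverman} that $h$ is
$\rho(h)^{-2}$-Lipschitz and that
\begin{equation}
\label{eq:resultant}
 \rho(h)\|y\|^d\leq\max\{|P(y)|,|Q(y)|\}\leq\|y\|^d
 \qquad(y\in\Cp).
\end{equation}

\section{Lipschitz estimates and the maximum principle}
\label{sec:tools}

This section contains three lemmas on Lipschitz maps, all coming
from Taylor expansion, and the form of the maximum principle that
we need.

\subsection{Estimates for Lipschitz maps}

\begin{lemma}
\label{lem:taylor}
Let $g\in\Cp(z)$ be $L$-Lipschitz. If $|g(0)|<1$, then
\begin{equation}
\label{eq:taylor}
 g(t)=\sum_{j\geq0}c_jt^j\quad\text{on }\DD(0,1/L),
 \qquad |c_j|\leq L^j,\qquad |c_1|=g^\#(0).
\end{equation}
Whatever the value of $g(0)$, all $x,y\in\PP(\Cp)$ satisfy
\begin{align}
 \Delta(g(x),g(y))
  &\leq\max\{g^\#(x)\Delta(x,y),\,L^2\Delta(x,y)^2\},
  \label{eq:distance}\\
 g^\#(y)&\leq\max\{g^\#(x),\,L^2\Delta(x,y)\}.
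  \label{eq:variation}
\end{align}
\end{lemma}

\begin{proof}
Suppose that $|g(0)|<1$. For $|t|<1/L$ we have
$\Delta(g(t),g(0))<1$, so $|g(t)|<1$. Thus $g$ has no pole in
$\DD(0,1/L)$, and Cauchy's estimates give \eqref{eq:taylor}.

If $\Delta(x,y)\geq1/L$, the two inequalities follow from
$\Delta\leq1$ and $g^\#\leq L$. Otherwise, compose $g$ on both
sides with isometries so that $x=g(x)=0$. The left sides become
$|g(y)|$ and $|g'(y)|$, where $|y|=\Delta(x,y)<1/L$. For $j\geq2$,
\eqref{eq:taylor} gives $|c_jy^j|\leq L^2|y|^2$ and
$|jc_jy^{j-1}|\leq L^2|y|$, as required.
\end{proof}

The next lemma converts derivative bounds into Lipschitz bounds.

\begin{lemma}
\label{lem:lipschitz}
Let $f\in\Cp(z)$ be $\Lambda$-Lipschitz, and suppose that
$(f^j)^\#\leq M$ on $\PP(\Cp)$ for $0\leq j\leq n$. Then $f^j$ is
$(\Lambda M)^2$-Lipschitz for $0\leq j\leq n$.
\end{lemma}

\begin{proof}
The case $j=0$ of the hypothesis gives $M\geq1$. Fix $x,y$, and put
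$\delta_j=\Delta(f^j(x),f^j(y))$ and $a_j=f^\#(f^j(x))$. By
\eqref{eq:distance},
\[
 \delta_{j+1}\leq\max\{a_j\delta_j,\,\Lambda^2\delta_j^2\}.
\]
For $0\leq i\leq j\leq n$, the product $a_i\cdots a_{j-1}$ equals
$(f^{j-i})^\#(f^i(x))$, which is at most $M$. Iterating the
recursion therefore gives
\[
 \delta_j\leq
 M\max\{\delta_0,\,\Lambda^2\delta_0^2,\ldots,
        \Lambda^2\delta_{j-1}^2\}
 \qquad(1\leq j\leq n).
\]
If $\delta_0\leq(\Lambda M)^{-2}$, then
$\Lambda^2(M\delta_0)^2\leq\delta_0$, and induction on $j$ yields
$\delta_j\leq M\delta_0$. If $\delta_0>(\Lambda M)^{-2}$, then
$\delta_j\leq1<(\Lambda M)^2\delta_0$.
\end{proof}

The following form of Hensel's lemma is our only source of
repelling points.

\begin{lemma}
\label{lem:closing}
Let $F\in\Cp(z)$ be $L$-Lipschitz and have no repelling fixed
point. If $\Delta(F(x),x)\leq L^{-2}$, then $F^\#(x)\leq1$.
\end{lemma}

\begin{proof}
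Suppose that $F^\#(x)>1$, so that $L>1$. Conjugate by an isometry
to make $x=0$. Then \eqref{eq:taylor} applies to $F$, with
$|c_0|\leq L^{-2}$ and $|c_1|>1$. On $\Dbar(0,L^{-2})$ we have
\[
 |c_jt^{j-1}|\leq L^{2-j}\leq1\qquad(j\geq2).
\]
Hence $|F'|=|c_1|>1$ throughout this disk. Moreover, at radius
$L^{-2}$ the linear term $(c_1-1)t$ of $F(t)-t$ strictly dominates
all other terms, so $F(t)-t$ has a zero in the disk. This zero is a
repelling fixed point, a contradiction.
\end{proof}

\subsection{The maximum principle}

The next statement is the usual maximum principle on an affinoid
subset of the line, phrased in terms of classical points. We include
a proof for convenience. It uses the basic topology of the Berkovich
projective line \cite[Chapters~2 and~9]{baker-rumely}: this space is
compact and uniquely arcwise connected, and a nonconstant rational
map acts on it as a continuous open map that preserves the types of
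points. We write $\zeta(a,r)$ for the point associated with
$\Dbar(a,r)$, and $|\cdot|_\zeta$ for the seminorm at a point
$\zeta$.

\begin{lemma}
\label{lem:maximum}
Let $\eta,\tau\in|\Cp^\times|$, let $u\in\Cp(z)$ be nonconstant,
and put
\[
 X=\{x\in\Dbar(0,\eta):|u(x)|\geq\tau\},
\]
where $|u|=\infty$ at poles. Let $\Phi\in\Cp(z)$ be nonzero with no
pole in $X$, and let $S\subset\Cp$ be finite. For each $z\in X$
there is $x\in X$ such that $|\Phi(x)|\geq|\Phi(z)|$ and
\[
 |u(x)|=\tau\qquad\text{or}\qquad
 |x-s|\geq\eta\ \text{ for all }s\in S.
\]
\end{lemma}

\begin{proof}
Let $\XX$ be the compact subset of the Berkovich line defined by the
same inequalities as $X$. A boundary point of $\XX$ either equals
$\zeta(0,\eta)$ or is mapped to $\zeta(0,\tau)$ by $u$. In both
cases it has type~II.

Some boundary point $\zeta$ satisfies $|\Phi|_\zeta\geq|\Phi(z)|$.
If $\Phi$ is constant, any boundary point will do, and one exists by
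connectedness. Otherwise, note that the compact set $\Phi(\XX)$
contains $\Phi(z)$ and omits $\infty$. The arc from $\Phi(z)$ to
$\infty$ therefore meets its boundary at a point $\Phi(\zeta)$ with
$\zeta\in\XX$. The absolute value does not decrease along this arc,
so $|\Phi|_\zeta\geq|\Phi(z)|$. Since $\Phi$ is open, $\zeta$ is not
an interior point of $\XX$.

Write $\zeta=\zeta(a,r)$. As the residue field is infinite, we may
choose $x\in\Dbar(a,r)$ at distance at least $r$ from $S$ and from
all finite zeros and poles of $u$ and $\Phi$. Then
$|u(x)|=|u|_\zeta$ and $|\Phi(x)|=|\Phi|_\zeta$, and in particular
$x\in X$. Finally, either $|u|_\zeta=\tau$ or $r=\eta$.
\end{proof}

\section{The derivative bound away from the critical values}
\label{sec:estimate}

We now prove the main estimate. It concerns a single composition
$h\circ g$ and involves no iteration. Its strength lies in the
exponent $4/d$, which is small when $h$ has large degree.

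\begin{theorem}
\label{thm:estimate}
Let $h\in\Cp(z)$ have degree $d\geq2$ and set of critical values
$V$, and let $\eta\in|\Cp^\times|$ with $\eta<1$. There is a
constant $C\geq1$, depending only on $h$ and $\eta$, with the
following property. If $g\in\Cp(z)$ is nonconstant and
$L$-Lipschitz, and $h\circ g$ has no repelling fixed point, then
\[
 g^\#(z)\leq CL^{4/d}
 \qquad\text{whenever }\Delta(z,V)>\eta.
\]
\end{theorem}

In this section, $h=P/Q$ is written as in \eqref{eq:resultant},
$\rho=\rho(h)$, and $F=h\circ g$. We first bound $h^\#$ from below
and compute the size of the auxiliary function.

\begin{lemma}
\label{lem:lower}
There is $\sigma>0$ such that $h^\#(y)\geq\sigma$ whenever
$\Delta(h(y),V)>\eta$.
\end{lemma}

\begin{proof}
The critical points $\omega_1,\ldots,\omega_{2d-2}$ of $h$ are the
roots of the nonzero polynomial $W=P'Q-PQ'$, together with $\infty$
repeated $2d-2-\deg W$ times. Using \eqref{eq:resultant} and
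factoring $W$, we find a constant $\kappa>0$ such that
\[
 h^\#(y)=\frac{|W(y)|\,\|y\|^2}{\max\{|P(y)|,|Q(y)|\}^2}
 \geq\frac{|W(y)|}{\|y\|^{2d-2}}
 =\kappa\prod_{i=1}^{2d-2}\Delta(y,\omega_i).
\]
The resulting inequality extends to $y=\infty$ by continuity. If
$\Delta(h(y),V)>\eta$, then $\Delta(y,\omega_i)>\rho^2\eta$ for
every $i$, because $h$ is $\rho^{-2}$-Lipschitz. Take
$\sigma=\kappa(\rho^2\eta)^{2d-2}$.
\end{proof}

Since $\deg F\geq2$, the map $F$ is not the identity, and we may
define the nonzero rational function
\begin{equation}
\label{eq:Phi}
 \Phi(x)=\frac{g'(x)^d}{\bigl(P(g(x))-xQ(g(x))\bigr)^2}.
\end{equation}

\begin{lemma}
\label{lem:size}
If $|x|\leq1$ and $F(x)\ne x$, then $x$ is not a pole of $\Phi$,
and
\[
 \frac{g^\#(x)^d}{\Delta(F(x),x)^2}
 \leq|\Phi(x)|\leq
 \frac{g^\#(x)^d}{\rho^2\,\Delta(F(x),x)^2}.
\]
\end{lemma}

\begin{proof}
Suppose first that $y=g(x)$ is finite. Since $\|x\|=1$,
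\[
 |g'(x)|=g^\#(x)\|y\|^2,\qquad
 |P(y)-xQ(y)|=\Delta(F(x),x)\max\{|P(y)|,|Q(y)|\}.
\]
Substitute these into \eqref{eq:Phi} and apply
\eqref{eq:resultant}. The factors $\|y\|^{2d}$ cancel, which gives
both inequalities. They extend to the poles of $g$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Since $|\Cp^\times|$ is dense in $\mathbf R_{>0}$, it suffices to
treat $L\in|\Cp^\times|$. Conjugate $h$ and $g$ by one isometry so
that $z=0$. This changes none of $L$, $\rho$, and $\sigma$. Put
\[
 u(x)=F(x)-x,\qquad
 \tau=\eta\rho^4L^{-2},\qquad
 \gamma=\max\{1/\sigma,1/\eta\},
\]
and let $S$ be the set of finite zeros and poles of $g$. For
$x\in\Dbar(0,\eta)$, we have $\Delta(F(x),x)=\min\{1,|u(x)|\}$.
We claim that such a point satisfies $g^\#(x)\leq\gamma$ in each of
the following two situations.

\begin{enumerate}
\item Suppose that $|u(x)|\leq\tau$. The map $F$ is
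$\rho^{-2}L$-Lipschitz and $\tau\leq(\rho^{-2}L)^{-2}$, so
Lemma~\ref{lem:closing} gives $F^\#(x)\leq1$. Also
$|F(x)|\leq\eta<\Delta(0,V)$, so $\Delta(F(x),V)>\eta$. By
Lemma~\ref{lem:lower}, $h^\#(g(x))\geq\sigma$. The chain rule now
gives $g^\#(x)\leq1/\sigma$.

\item Suppose that $|x-s|\geq\eta$ for all $s\in S$. We have
$g'(x)/g(x)=\sum_{s\in S}n_s/(x-s)$ with integers $n_s$. Hence
$|g'(x)|\leq|g(x)|/\eta$, and $g^\#(x)\leq1/\eta$.
\end{enumerate}

If $|u(0)|\leq\tau$, then $g^\#(0)\leq\gamma$ by~(1). Otherwise,
zero belongs to
\[
 X=\{x\in\Dbar(0,\eta):|u(x)|\geq\tau\},
\]
on which $\Phi$ has no pole by Lemma~\ref{lem:size}.
Lemma~\ref{lem:maximum} provides $x\in X$ with
$|\Phi(x)|\geq|\Phi(0)|$ to which (1) or (2) applies. Since
$\Delta(F(0),0)\leq1$ and $\Delta(F(x),x)\geq\tau$,
Lemma~\ref{lem:size} yields
\[
 g^\#(0)^d\leq|\Phi(0)|\leq|\Phi(x)|
 \leq\frac{\gamma^d}{\rho^2\tau^2}
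 =\frac{\gamma^d}{\eta^2\rho^{10}}\,L^4.
\]
In both cases the theorem holds with
$C=\gamma(\eta^2\rho^{10})^{-1/d}$.
\end{proof}

\section{The uniform derivative bound}
\label{sec:uniform}

We finish by applying Theorem~\ref{thm:estimate} with $h$ and $g$
both iterates of $f$.

\begin{theorem}
\label{thm:uniform}
Let $f\in\Cp(z)$ have degree at least two, and suppose that
$\Rep(f)=\varnothing$. Then the spherical derivatives $(f^n)^\#$
are bounded on $\PP(\Cp)$ independently of $n$, and the iterates of
$f$ have a common Lipschitz constant. In particular,
$\JI(f)=\varnothing$.
\end{theorem}

Fix such a map $f$ and a Lipschitz constant $\Lambda$ for it.
Theorem~\ref{thm:estimate} gives no information near a certain
finite set. The next lemma shows that an orbit gains only a bounded
amount of derivative while it stays near such a set.

\begin{lemma}
\label{lem:finite}
Let $V\subset\PP(\Cp)$ have $N\geq1$ elements. There is
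$\eta\in|\Cp^\times|$ with $\eta<1$ such that, for all
$x\in\PP(\Cp)$ and $m\geq0$,
\[
 \Delta(f^j(x),V)\leq\eta\ \text{ for }0\leq j<m
 \quad\Longrightarrow\quad
 (f^m)^\#(x)\leq\Lambda^N.
\]
\end{lemma}

\begin{proof}
For $v\in V$, put $b(v)=\max\{f^\#(v),\Lambda^{-N}\}\leq\Lambda$.
The product of $b$ over a cycle contained in $V$ is at most one.
Indeed, either it is the absolute value of the multiplier, or one
factor equals $\Lambda^{-N}$ and there are fewer than $N$ other
factors.

Choose $\eta$ so small that $\Lambda^2\eta<\Lambda^{-N}$, and that
$\Lambda\eta<\Delta(f(v),w)$ whenever $v,w\in V$ and $f(v)\ne w$.
For $0\leq j<m$, pick $v_j\in V$ within distance $\eta$ of
$f^j(x)$. By \eqref{eq:variation} and the chain rule,
\[
 (f^m)^\#(x)\leq b(v_0)\cdots b(v_{m-1}).
\]
For $j+1<m$ we have $\Delta(f(v_j),v_{j+1})\leq\Lambda\eta$, which
forces $v_{j+1}=f(v_j)$. Thus $v_0,\ldots,v_{m-1}$ is an orbit
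segment inside $V$. It consists of full turns around a cycle and at
most $N$ further points. The product is therefore at most
$\Lambda^N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Choose an iterate $h=f^k$ of degree $d\geq9$. Let $V$ be its set of
critical values and $N$ the cardinality of $V$. Take $\eta$ from
Lemma~\ref{lem:finite}, and then $C$ from
Theorem~\ref{thm:estimate}. Fix $n\geq0$ and put
\[
 M_n=\max_{0\leq j\leq n}\ \sup_{x\in\PP(\Cp)}(f^j)^\#(x),
\]
so that $1\leq M_n\leq\Lambda^n$.

For $0\leq j\leq n$, the map $f^j$ is $(\Lambda M_n)^2$-Lipschitz by
Lemma~\ref{lem:lipschitz}, and $h\circ f^j=f^{k+j}$ has no repelling
fixed point. Theorem~\ref{thm:estimate} gives
\begin{equation}
\label{eq:away}
 (f^j)^\#(z)\leq C(\Lambda M_n)^{8/d}\leq C\Lambda M_n^{8/9}
 \qquad\text{whenever }\Delta(z,V)>\eta.
\end{equation}

Now let $x\in\PP(\Cp)$ be arbitrary and $0\leq j\leq n$. Let $m$ be
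the least index in $\{0,\ldots,j-1\}$ with
$\Delta(f^m(x),V)>\eta$, or put $m=j$ if there is none. In the
factorization
\[
 (f^j)^\#(x)=(f^m)^\#(x)\cdot(f^{j-m})^\#(f^m(x)),
\]
the first factor is at most $\Lambda^N$ by Lemma~\ref{lem:finite}.
The second equals one if $m=j$, and is bounded by \eqref{eq:away}
otherwise. Taking the supremum over $x$ and $j$, we obtain
\[
 M_n\leq C\Lambda^{N+1}M_n^{8/9}.
\]
As $M_n$ is finite, it follows that $M_n\leq M$, where
$M=(C\Lambda^{N+1})^9$ does not depend on $n$. By
Lemma~\ref{lem:lipschitz}, every iterate of $f$ is
$(\Lambda M)^2$-Lipschitz. The iterates are thus equicontinuous on
all of $\PP(\Cp)$, and $\JI(f)=\varnothing$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Rep(f)\ne\varnothing$, the equality is
Theorem~\ref{thm:bezivin}. If $\Rep(f)=\varnothing$, both sides are
empty by Theorem~\ref{thm:uniform}.
\end{proof}

\begin{remark}
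The proof of Theorem~\ref{thm:uniform} is valid over any
algebraically closed field that is complete for a nontrivial
non-Archimedean absolute value. Characteristic zero was used only to
know that the iterates of $f$ have nonzero derivative. This holds
whenever $f'\not\equiv0$. If $f'\equiv0$, then $M_n=1$ for all $n$,
and Lemma~\ref{lem:lipschitz} applies directly.
\end{remark}

\section*{Disclosure of AI assistance}

This paper, including its proofs, was written by Claude, an AI
system developed by Anthropic.

\end{document}
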